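\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bbm,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cS}{\mathscr{S}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\ocC}{\overline{\mathscr{C}}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\I}{\mathcal{I}}
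\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}

\title[Duflo algebras and $2$-representations of Soergel bimodules]{Duflo algebras and $2$-representations of Soergel bimodules for arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be any Coxeter group of finite rank. Every $2$-representation of its Soergel bimodules has a finite filtration whose layers are direct sums of $2$-representations concentrated on a single two-sided cell. We identify the latter, together with their short exact sequences, with the $2$-representations of a positively graded monoidal category whose degree zero part is Lusztig's asymptotic category. This proves a conjecture of Mackaay, Miemietz and Vaz, and matches the tempered simple $2$-representations with the simple $2$-representations of asymptotic categories. The key step is that every Duflo involution is a separable Frobenius algebra modulo higher cells. We also show that it need not be a Frobenius algebra before passing to this quotient, which disproves a conjecture of Klein and of Elias and Hogancamp.
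\end{abstract}

\maketitle

\section*{Introduction}

As for modules over an algebra, there are two basic problems about $2$-representations: to find the simple ones, and to understand how they can be glued together. Simple $2$-representations were introduced in \cite{MM}. Extensions were taken up by Chan and Mazorchuk \cite{ChMa} and by Chan and Miemietz \cite{ChMi}, who describe the short exact sequences with a prescribed middle term by coidempotent subcoalgebras. Their theorem takes a given $2$-representation apart, but does not say which $2$-representations exist.

The central example is the monoidal category $\cS$ of Soergel bimodules of a Coxeter group $W$. For finite $W$, Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang \cite{MMMTZ2} identified the graded simple $2$-representations of $\cS$ with those of Lusztig's asymptotic categories $\cA_\Hc$, where one diagonal $H$-cell $\Hc$ is chosen in each two-sided cell. For infinite $W$, Mackaay, Miemietz and Vaz \cite{MMV} obtained an analogue when $\Hc$ contains the longest element of a finite parabolic subgroup, and conjectured in their introduction that this restriction can be removed. Their result reaches all two-sided cells in affine type $A$, but not, for instance, the cell of $\ba$-value $7$ in type $\widetilde D_4$. Both papers concern simple $2$-representations. This leaves three questions.
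\begin{itemize}
\item What are the simple $2$-representations of $\cS$, for arbitrary $W$ and an arbitrary two-sided cell?
\item What governs the extensions between $2$-representations belonging to the same cell?
\item Does the algebra attached to a Duflo involution, on which \cite{MMMTZ2} and \cite{MMV} rest, exist in $\cS$ itself?
\end{itemize}

We call a $2$-representation $\J$-pure if it is concentrated on the two-sided cell $\J$ (Definition \ref{def:pure}). To each diagonal $H$-cell $\Hc\subset\J$ we attach a positively graded monoidal category $\cT_\Hc$ with degree zero part $\cA_\Hc$. For every $W$ of finite rank, Theorem \ref{thm-main} gives the following.
\begin{itemize}
\item Every $2$-representation of $\cS$ is a finite iterated extension of direct sums of pure ones. Every simple $2$-representation is pure.
\item The $\J$-pure $2$-representations of $\cS$ form a $2$-category biequivalent to that of all $2$-representations of $\cT_\Hc$. The biequivalence respects simplicity and short exact sequences.
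\item Those which factor through the $\J$-simple quotient of $\cS$ correspond to the $2$-representations of the trivial $\bbZ$-cover of $\cA_\Hc$. For simple $2$-representations, this is the correspondence conjectured in \cite{MMV}.
\item The simple $\J$-pure $2$-representations which are tempered, meaning that grading shifts stay bounded, are in bijection with the simple $2$-representations of $\cA_\Hc$.
\end{itemize}
For an affine Weyl group of any type, tempered simple $2$-representations are thus parametrised by a unipotent class and a simple module category over the representations of its reductive centraliser (Corollary \ref{cor:affine}). The positive part of $\cT_\Hc$ cannot be discarded: every infinite $W$ has a simple $2$-representation on which it acts non-trivially (Proposition \ref{prop:nontempered}).

The proof rests on Theorem \ref{thm:duflo}, which says that the bimodule $\rB_d$ of any Duflo involution $d$ is a separable Frobenius algebra modulo higher cells. In the smaller $\J$-simple quotient this was known for finite $W$ \cite{MMMTZ2} and for the cells treated in \cite{MMV}. We cut the algebra out of $\rB_d\rB_d$ by a degree argument in the spirit of Lusztig's truncated convolution. We then split its multiplication using the relative hard Lefschetz theorem of Elias and Williamson \cite{EW2}, who applied that theorem to the rigidity of asymptotic categories. No finiteness assumption on the cell is needed.

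Klein \cite{Kl} and Elias and Hogancamp \cite{EH} conjectured that $\rB_d$ is a graded Frobenius algebra already in $\cS$. Theorem \ref{thm:counter} shows that this fails in type $D_m$ for every $m\geq4$, so the third question has a negative answer.

We do not classify extensions between layers of different $\ba$-value, and we do not compute the positive part of $\cT_\Hc$ in general.

Section \ref{sec:rec} states the results we use. Section \ref{sec:prelim} develops Morita theory for a separable algebra in the form we need. Section \ref{sec:duflo} constructs the Duflo algebra, determines its bimodules and ends with the main theorem. Section \ref{sec:eg} contains the examples.

\section{Recollections}\label{sec:rec}

All categories are $\bbC$-linear, additive, essentially small and idempotent complete. Unless stated otherwise, their morphism spaces are finite dimensional, so that they are Krull--Schmidt.

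\subsection{$2$-representations and their extensions}

We regard a monoidal category $\cC$ as a $2$-category with one object, write its product as juxtaposition and suppress coherence isomorphisms. A {\bf $2$-representation} of $\cC$ is a left $\cC$-module category $\bfM$. We allow infinitely many indecomposable objects, so the almost finitary birepresentations of \cite{MMV} are included.

A {\bf sub-$2$-representation} is a full $\cC$-stable subcategory closed under direct sums and summands. A non-zero $\bfM$ is {\bf transitive} if it has no proper non-zero sub-$2$-representation, and {\bf simple} if it has no proper non-zero $\cC$-stable ideal. Simple $2$-representations are transitive.

As in \cite{ChMi}, a sequence $0\to\bfN\to\bfM\to\bfK\to0$ is {\bf short exact} if the first functor is fully faithful, and the second is full and dense with kernel the ideal $[\bfN]$ of morphisms factoring through the image of $\bfN$. We write $\bfM/\bfN$ for $\bfM/[\bfN]$.

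\subsection{Soergel bimodules}

Let $(W,S)$ be a Coxeter system with $S$ finite. Let $\mathfrak h$ be the real reflection faithful representation used in \cite{EW1}, and fix $\rho\in\mathfrak h^*$ which is positive on all simple coroots. Let $R=\operatorname{Sym}(\mathfrak h^*)\otimes\bbC$, with $\mathfrak h^*$ in degree $2$. We denote by $\cS$ the monoidal category of Soergel $R$-bimodules and degree zero maps, and by $(i)$ the grading shift. In a $2$-representation of $\cS$, we put $X(i)=R(i)X$.

Let $P_{y,x}$ be the Kazhdan--Lusztig polynomials, and put $\Delta(x)=\ell(x)-2\deg P_{e,x}$. Let $h_{x,y,z}=\sum_i h^i_{x,y,z}v^i$ be the structure constants of the Kazhdan--Lusztig basis; they satisfy $h^i_{x,y,z}=h^{-i}_{x,y,z}$. The following facts come from \cite{So,EW1}.
\begin{enumerate}[(S1)]
\item The indecomposable objects of $\cS$ are the $\rB_x(i)$ with $x\in W$ and $i\in\bbZ$, where $\rB_e=\one=R$. The object $\rB_{x^{-1}}$ is both left and right dual to $\rB_x$, and $\rB_z(i)$ has multiplicity $h^i_{x,y,z}$ in $\rB_x\rB_y$.
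\item The space $\Hom(\rB_x,\rB_y(i))$ is zero for $i<0$ and has dimension $\delta_{x,y}$ for $i=0$.
\item We have $\Hom(\one,\rB_x(i))=0=\Hom(\rB_x,\one(i))$ for $i<\Delta(x)$.
\item Let $Q$ be the fraction field of $R$. Then $-\otimes_RQ$ is a monoidal functor to $Q$-bimodules, and $\rB_x\otimes_RQ\cong\bigoplus_yQ_y^{\oplus P_{y,x}(1)}$, where $Q_y$ is $Q$ with its right action twisted by $y$.
\end{enumerate}
We view $\rho$ as a morphism $\one\to\one(2)$. Inserting it between two factors gives $L\colon\rB_x\rB_y\to\rB_x\rB_y(2)$. The relative hard Lefschetz theorem \cite[Theorem 1.2]{EW2} can be stated as follows.
\begin{enumerate}[(S1)]\setcounter{enumi}{4}
\item Write $\rB_x\rB_y=\bigoplus_i\rP_i(i)$, where each $\rP_i$ is a direct sum of unshifted $\rB_z$. For $i\geq0$, the component $\rP_i\to\rP_{-i}$ of $L^i$ is an isomorphism.
\end{enumerate}

\subsection{Cells}

Write $x\leq_Jy$ if $\rB_y$ is a summand of $\rF\rB_x\rG$ for some $\rF,\rG\in\cS$. The preorders $\leq_L$ and $\leq_R$ are obtained by requiring $\rG=\one$ and $\rF=\one$, respectively. These preorders are opposite to those of \cite{Lu3}. Their equivalence classes are the two-sided, left and right {\bf cells}.

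Lusztig's function $\ba(z)=\max_{x,y}\deg h_{x,y,z}$ is bounded on $W$, by a theorem of Chen and Hu \cite{CH}. Together with the positivity proved in \cite{EW1}, this implies Lusztig's properties P1--P15, see \cite[Chapters 14, 15 and 18]{Lu3}. We use the following consequences.
\begin{enumerate}[(C1)]
\item If $x\leq_Jy$, then $\ba(x)\leq\ba(y)$, with equality only if $x\sim_Jy$. The same holds for $\leq_L$ and $\leq_R$. Moreover, $x\sim_Jx^{-1}$.
\item We have $\ba(x)\leq\Delta(x)$. Each left cell and each right cell contains exactly one element with $\ba=\Delta$. It squares to $e$ and is called a {\bf Duflo involution}.
\item Put $t_xt_y=\sum_zh^{\ba(z)}_{x,y,z}t_z$ and let $d$ be a Duflo involution. Then $t_dt_x=t_x$ if $x\sim_Rd$, and $t_dt_x=0$ otherwise. Likewise, $t_xt_d=t_x$ if $x\sim_Ld$, and $t_xt_d=0$ otherwise.
\end{enumerate}
The {\bf diagonal $H$-cell} of $d$ is $\Hc=\{x\mid x\sim_Ld\text{ and }x\sim_Rd\}$.

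\section{Preliminary results}\label{sec:prelim}

In this section, $\cC$ is any monoidal category whose objects have left and right duals. We write $\rF^\vee$ for the dual which acts as the left adjoint of $\rF$. The results are variants of the Morita theory of module categories \cite{Os} and of the double centraliser theorem of \cite{MMMTZ1,MMV}. We give proofs because we need them without finiteness or simplicity assumptions.

\subsection{Separable algebras}

Let $(\rA,\mu,\eta)$ be a {\bf separable} algebra in $\cC$, that is, one for which $\mu$ has a section as a morphism of bimodules. The following standard consequences hold for modules in any $2$-representation.
\begin{enumerate}[(a)]
\item The action $\rA Y\to Y$ of a module $Y$ has a section which is a module morphism and is natural in $Y$. Similarly, a bimodule $\rE$ is a summand of the free bimodule $\rA\rE\rA$.
\item A morphism of modules or bimodules is a split monomorphism if it is one on the underlying objects.
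\item For a right module $\rE$ in $\cC$ and a left module $Y$, the coequaliser $\rE\otimes_\rA Y$ of $\rE\rA Y\rightrightarrows\rE Y$ exists. It is the image of an idempotent on $\rE Y$ and is preserved by every linear functor.
\end{enumerate}

Let $\cT$ be the category of $\rA$-bimodules in $\cC$, with product $\otimes_\rA$ and unit $\rA$. For a $2$-representation $\bfM$ of $\cC$, let $\Res\bfM$ be the category of left $\rA$-modules in $\bfM$. It is a $2$-representation of $\cT$. We omit the forgetful functor from the notation, and put
$$\bfM^\rA=\add\{\rF Y\mid\rF\in\cC,\ Y\in\Res\bfM\}=\add\{\rF\rA X\mid\rF\in\cC,\ X\in\bfM\}.$$
Note that $\Res\bfM^\rA=\Res\bfM$. We call $\bfM$ {\bf $\rA$-generated} if $\bfM=\bfM^\rA$.

The functor $Y\mapsto\rF Y$ from $\Res\bfM$ to $\bfM$ has a left adjoint:
\begin{equation}\label{eq:adj}
\Hom_\bfM(X,\rF Y)\cong\Hom_{\Res\bfM}(\rA\rF^\vee X,Y).
\end{equation}

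\begin{lemma}\label{lem:unit}
For each $X'\in\bfM^\rA$ there is $\rF\in\cC$ such that every morphism $f\colon X\to X'$ lies in the ideal generated by $\rF\rA\rF^\vee f$. In particular, sub-$2$-representations of $\rA$-generated $2$-representations are $\rA$-generated.
\end{lemma}

\begin{proof}
Let $X'$ be a summand of $\rF Y$, and let $\theta$ be the unit of the adjunction \eqref{eq:adj}. By the triangle identity, $\theta_{\rF Y}$ is a split monomorphism. Hence so is $\theta_{X'}\colon X'\to\rF\rA\rF^\vee X'$. Both claims follow, the first because $\theta_{X'}\circ f=(\rF\rA\rF^\vee f)\circ\theta_X$.
\end{proof}

\subsection{A Morita theorem}

\begin{proposition}\label{prop:morita}
The assignment $\Res$ is a biequivalence from the $2$-category of $\rA$-generated $2$-representations of $\cC$ to the $2$-category of $2$-representations of $\cT$.
\end{proposition}

\begin{proof}
Within this proof we allow infinite dimensional morphism spaces. The category $\Res\cC$ of left $\rA$-modules in $\cC$ has a left action of $\cT$ and a commuting right action of $\cC$. Let $\bfN$ be a $2$-representation of $\cT$, with action denoted by $*$. Let $\Coind\bfN$ be the category of $\cT$-module functors $\Phi\colon\Res\cC\to\bfN$, on which $\cC$ acts by $(\rF\Phi)(\rZ)=\Phi(\rZ\rF)$. There are morphisms of $2$-representations
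\begin{align*}
u_\bfM&\colon\bfM\to\Coind\Res\bfM,& u_\bfM(X)(\rZ)&=\rZ X,\\
e_\bfN&\colon\bfN\to\Res\Coind\bfN,& e_\bfN(Y)(\rZ)&=(\rZ\rA)*Y,
\end{align*}
natural in $\bfM$ and $\bfN$. Here $\rA$ acts on $e_\bfN(Y)$ through $\rZ\mu\colon\rZ\rA\rA\to\rZ\rA$. The functor $e_\bfN$ is a $\cT$-module functor because, for $\rE\in\cT$, both $\rE\otimes_\rA e_\bfN(Y)$ and $e_\bfN(\rE*Y)$ are canonically the functor $\rZ\mapsto(\rZ\rE)*Y$.

We first show that $e_\bfN$ is an equivalence. An $\rA$-module in $\Coind\bfN$ is a functor $\Phi$ with an associative unital action $\alpha_\rZ\colon\Phi(\rZ\rA)\to\Phi(\rZ)$. For $\rE\in\cT$ with right action $r$, let $\widehat\Phi(\rE)$ be the coequaliser of
$$\alpha_\rE,\ \Phi(r)\colon\Phi(\rE\rA)\rightrightarrows\Phi(\rE).$$
As in (c), it is the image of an idempotent built from the section of $\mu$. Thus $\widehat\Phi\colon\cT\to\bfN$ is a $\cT$-module functor, and so $\widehat\Phi\cong-*\widehat\Phi(\rA)$. The maps $\alpha_\rZ$ induce isomorphisms $\widehat\Phi(\rZ\rA)\cong\Phi(\rZ)$, under which $\widehat\Phi(\rZ\mu)$ corresponds to $\alpha_\rZ$. Therefore $\Phi\cong e_\bfN(\widehat\Phi(\rA))$, naturally in $\Phi$. Conversely, for $\Phi=e_\bfN(Y)$, the object $\widehat\Phi(\rA)$ is the coequaliser of $(\rA\rA\rA)*Y\rightrightarrows(\rA\rA)*Y$, which is naturally $Y$. Hence $\Phi\mapsto\widehat\Phi(\rA)$ is inverse to $e_\bfN$.

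For $Y\in\Res\bfM$ we have $(\rZ\rA)\otimes_\rA Y\cong\rZ Y$. So $\Res(u_\bfM)\cong e_{\Res\bfM}$ is an equivalence. By \eqref{eq:adj}, the functor $u_\bfM$ is then bijective on morphisms into objects of the form $\rF Y$, and every object of this form in its target lies in its essential image. By idempotent completeness, $u_\bfM$ restricts to an equivalence $\bfM^\rA\to(\Coind\Res\bfM)^\rA$.

Thus $\bfN\mapsto(\Coind\bfN)^\rA$ is inverse to $\Res$. By \eqref{eq:adj}, it preserves finite dimensionality of morphism spaces.
\end{proof}

\subsection{Ideals and short exact sequences}

For a stable ideal $\I$ of $\bfM$, let $\Res\I$ consist of the module morphisms which lie in $\I$. This ideal is $\cT$-stable, since $\rE\otimes_\rA f$ is a retract of $\rE f$.

\begin{proposition}\label{prop:ideals}
Let $\bfM$ be $\rA$-generated. Then $\I\mapsto\Res\I$ is a bijection between the stable ideals of $\bfM$ and those of $\Res\bfM$, and $\Res(\bfM/\I)\simeq\Res\bfM/\Res\I$. The biequivalence of Proposition \ref{prop:morita} preserves and reflects simplicity and short exact sequences.
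\end{proposition}

\begin{proof}
For a stable ideal $\K$ of $\Res\bfM$, put $\K^\sharp=\{f\mid\rA\rF f\in\K\text{ for all }\rF\in\cC\}$. This is a stable ideal of $\bfM$. For a module morphism $f$, we have $\rA\rF f=(\rA\rF\rA)\otimes_\rA f$, and $f$ is a retract of $\rA f$ by (a). Hence $\Res\K^\sharp=\K$. The inclusion $\I\subset(\Res\I)^\sharp$ is clear, and the opposite one follows from Lemma \ref{lem:unit}. This gives the bijection, and the claim about simplicity.

The functor $\Res\bfM\to\Res(\bfM/\I)$ has kernel $\Res\I$. It is full on free modules by \eqref{eq:adj}. Since all modules are summands of free ones, and idempotents lift along surjections of finite dimensional algebras, it is full and dense.

Let $\bfM'$ be a sub-$2$-representation of $\bfM$. If a module morphism factors in $\bfM$ through $X\in\bfM'$, then by (a) it factors in $\Res\bfM$ through $\rA X$. So $\Res[\bfM']=[\Res\bfM']$, and $\Res$ preserves short exact sequences.

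Conversely, let $\bfN'$ be a sub-$2$-representation of $\Res\bfM$, and put $\bfM'=\add\{\rF Y\mid \rF\in\cC,\ Y\in\bfN'\}$. A module whose underlying object is a summand of such an $\rF Y$ is a summand of $(\rA\rF\rA)\otimes_\rA Y\in\bfN'$. Hence $\bfN'=\Res\bfM'$. So, up to equivalence, every short exact sequence over $\cT$ is the image of one over $\cC$. Being a biequivalence, $\Res$ therefore reflects exactness.
\end{proof}

\section{Duflo algebras and extensions}\label{sec:duflo}

\subsection{Pure $2$-representations}

\begin{definition}\label{def:pure}
Let $\J$ be a two-sided cell. A $2$-representation $\bfM$ of $\cS$ is {\bf $\J$-pure} if it is annihilated by all $\rB_z$ with $z\not\leq_J\J$, and $\bfM=\add\{\rB_xX\mid x\in\J,\ X\in\bfM\}$.
\end{definition}

If $\bfM\neq0$ is $\J$-pure, then $\J$ is the greatest cell not annihilating $\bfM$, that is, its {\bf apex} in the sense of \cite{ChMa}.

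\begin{lemma}\label{lem:filt}
Let $\bfM$ be a $2$-representation of $\cS$.
\begin{enumerate}[$($i$)$]
\item The sub-$2$-representations $\bfM^{\geq n}=\add\{\rB_xX\mid\ba(x)\geq n,\ X\in\bfM\}$ form a finite filtration of $\bfM$. The layer $\bfM^{\geq n}/\bfM^{\geq n+1}$ is a direct sum, over the cells $\J$ of $\ba$-value $n$, of $\J$-pure $2$-representations.
\item In a short exact sequence $0\to\bfN\to\bfM\to\bfK\to0$, the middle term is $\J$-pure if and only if both outer terms are.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Stability follows from (C1), and finiteness from the boundedness of $\ba$. For $\J$ of $\ba$-value $n$, let $\bfM_\J=\add\{\rB_xX\mid x\in\J\}$ inside $\bfM/\bfM^{\geq n+1}$. By (C1), this is a sub-$2$-representation.

Let $x\in\J$ and $z\not\leq_J\J$. Every summand $\rB_y(i)$ of $\rB_z\rB_x$ has $y\geq_Jx$ and $y\notin\J$, so $\ba(y)>n$. Thus $\rB_z$ annihilates $\bfM_\J$. By (C3), $\rB_x$ is a summand of a shift of $\rB_d\rB_x$ for some $d\in\J$. Hence $\bfM_\J$ is $\J$-pure.

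If $x'$ lies in another cell of $\ba$-value $n$, then $x'^{-1}\not\leq_J\J$. In $\bfM/\bfM^{\geq n+1}$ we therefore have $\Hom(\rB_{x'}X',\rB_xX)\cong\Hom(X',\rB_{x'^{-1}}\rB_xX)=0$. So the layer is the direct sum of the $\bfM_\J$.

(ii) Suppose $\bfN$ and $\bfK$ are $\J$-pure. Let $z\not\leq_J\J$, and let $d'$ be the Duflo involution with $d'\sim_Lz$. For $X\in\bfM$, the object $\rB_{d'}X$ vanishes in $\bfK$, so it lies in $\bfN$. Thus $\rB_z\rB_{d'}X=0$, and $\rB_zX=0$ by (C3). An indecomposable object of $\bfM$ either lies in $\bfN$, or is non-zero in $\bfK$ and is there a summand of some $\rB_xX$ with $x\in\J$. In the second case it is also a summand in $\bfM$, because its endomorphism ring is local. So $\bfM$ is $\J$-pure.

Conversely, purity clearly passes to quotients. Once the $\rB_z$ with $z\not\leq_J\J$ act by zero, purity means being $\rA$-generated for the separable algebra $\rA$ of Theorem \ref{thm:duflo}, whose proof is independent of this lemma. So purity passes to sub-$2$-representations by Lemma \ref{lem:unit}.
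\end{proof}

\subsection{Degrees inside a cell}

For the rest of this section, we fix a two-sided cell $\J$ of $\ba$-value $n$ and a Duflo involution $d\in\J$ with diagonal $H$-cell $\Hc$. Let $\cC$ be the quotient of $\cS$ by the ideal generated by the identities of all $\rB_z(i)$ with $z\not\leq_J\J$. It is a monoidal category with duals, in which the $\rB_x(i)$ with $x\in\J$ remain indecomposable and pairwise non-isomorphic. Their additive closure $\cD$ is stable under multiplication by $\cC$ on both sides.

We renormalise by setting
$$\rE_x=\rB_x(n)\quad(x\in\J),\qquad\rA=\rE_d,\qquad\cD_i=\add\{\rE_x(i)\mid x\in\J\}.$$
We use the notation $\cD_{\geq i}$, $\cD_{\leq i}$ and $\cD_{[i,j]}$ for the corresponding additive closures. By (S2), each $\cD_i$ is semisimple and $\Hom(\cD_i,\cD_j)=0$ for $j<i$.

Consequently, every $\rF\in\cD$ has a split subobject $\rF_{\geq i}\in\cD_{\geq i}$, through which all morphisms from $\cD_{\geq i}$ to $\rF$ factor uniquely. Dually, it has a split quotient $\rF_{\leq i}\in\cD_{\leq i}$, through which all morphisms from $\rF$ to $\cD_{\leq i}$ factor uniquely.

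By (S1) and the definition of $\ba$, and by (S3) and (C2), respectively,
\begin{gather}
\cD_i\cD_j\subset\cD_{[i+j,\,i+j+2n]},\label{eq:range}\\
\Hom(\one,\cD_{\leq-1})=0,\qquad\Hom(\cD_{\geq-2n+1},\one)=0.\label{eq:one}
\end{gather}
By (C3), we have
\begin{equation}\label{eq:extreme}
(\rA\rA)_{\leq0}\cong\rA,\qquad(\rA\rA)_{\geq2n}\cong\rA(2n).
\end{equation}

By \eqref{eq:range}, the category $\cD_{\geq0}$ is closed under products, and $\cD_{\geq1}$ is a two-sided ideal in it. So $\cD_0$ inherits an associative product $\rF\odot\rG=(\rF\rG)_{\leq0}$. This is Lusztig's truncated convolution, see \cite[Chapter 18]{Lu3} and \cite{EW2}, and it categorifies the product in (C3). The {\bf asymptotic category} $\cA_\Hc$ is $\add\{\rE_x\mid x\in\Hc\}$ with the product $\odot$.

Its {\bf trivial $\bbZ$-cover} $\cA_\Hc^\bbZ=\bigoplus_{i\in\bbZ}\cA_\Hc(i)$ is obtained by adjoining formal shifts, with no non-zero morphisms between different shifts. In the same way, a $2$-representation $\bfN_0$ of $\cA_\Hc$ gives a $2$-representation $\bfN_0^\bbZ$ of $\cA_\Hc^\bbZ$.

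\subsection{The Duflo algebra}

\begin{lemma}\label{lem:lefschetz}
Let $\mu\colon\rA\rA\to\rA$ and $\delta\colon\rA(2n)\to\rA\rA$ be non-zero morphisms in $\cC$. Then $\mu\circ L^n\circ\delta\colon\rA(2n)\to\rA(2n)$ is a non-zero scalar.
\end{lemma}

\begin{proof}
The morphism $\delta$ factors through $(\rA\rA)_{\geq2n}$, and $\mu$ factors through $(\rA\rA)_{\leq0}$. By \eqref{eq:extreme} and (S2), the induced morphisms are isomorphisms. Up to shift, these two objects are the images in $\cC$ of $\rP_n$ and $\rP_{-n}$ from (S5), for $x=y=d$. The component of $L^n$ between them is therefore an isomorphism.
\end{proof}

\begin{theorem}\label{thm:duflo}
The object $\rA$ is a separable algebra in $\cC$. It is a graded Frobenius algebra, with comultiplication $\delta\colon\rA(2n)\to\rA\rA$ and counit $\varepsilon\colon\rA\to\one(2n)$.
\end{theorem}

\begin{proof}
Put $\rG=\rB_d\rB_d=\rA\rA(-2n)$. Since $\rB_d$ is self-dual, evaluation and coevaluation make $\rG$ both an algebra and a coalgebra. By \eqref{eq:extreme}, we have $\rG_{\geq0}\cong\rA$ and $\rG_{\leq-2n}\cong\rA(-2n)$.

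As $\rA\rA\in\cD_{\geq0}$, the composite $\rA\rA\to\rG\rG\to\rG$ factors through $\rA$. So does the unit of $\rG$, by \eqref{eq:one}. Thus $\rA$ is a subalgebra of $\rG$; call its multiplication $\mu$.

Dually, $\rA(-2n)\rA(-2n)\in\cD_{\leq-2n}$ by \eqref{eq:range}. So the composite $\rG\to\rG\rG\to\rA(-2n)\rA(-2n)$ factors through the quotient $\rA(-2n)$. So does the counit of $\rG$, by \eqref{eq:one}. Thus $\rA(-2n)$ is a quotient coalgebra of $\rG$. Shifting its structure maps gives $\delta$ and $\varepsilon$. The unit and counit axioms show that $\mu$ and $\delta$ are non-zero.

It remains to prove that $\delta$ is a bimodule morphism and that $\mu$ splits. Give $\rA\rA$ the outer bimodule structure, and put $\rZ=(\rA\rA)_{\geq2n}$. Both $\rA\rZ$ and $\rZ\rA$ lie in $\cD_{\geq2n}$, so $\rZ$ is a sub-bimodule. The operator $L$ is inserted between the two factors, so by the interchange law it commutes with the outer actions. Hence
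$$\varphi=(\mu\circ L^n)|_\rZ\colon\rZ\to\rA(2n)$$
is a bimodule morphism. Now $\delta$ is an isomorphism onto $\rZ$, and $\varphi\circ\delta$ is a non-zero scalar $c$ by Lemma \ref{lem:lefschetz}. Therefore $\delta=c\varphi^{-1}$ is a bimodule morphism. Finally, $c^{-1}L^n\circ\delta$, shifted by $-2n$, is a bimodule section of $\mu$.
\end{proof}

\subsection{Bimodules over the Duflo algebra}

Let $\cT_\Hc$ be the monoidal category of $\rA$-bimodules in $\cC$. By (a), the underlying object of a bimodule lies in $\cD$. We say that a bimodule has {\bf degree} $i$ if this object lies in $\cD_i$.

\begin{proposition}\label{prop:bimod}
Every object of $\cT_\Hc$ is a direct sum of shifts of bimodules of degree zero. The bimodules of degree zero form a monoidal subcategory, and the forgetful functor is a monoidal equivalence from this subcategory to $\cA_\Hc$.
\end{proposition}

\begin{proof}
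For a bimodule $\rE$, each $\rE_{\geq i}$ is a sub-bimodule by \eqref{eq:range}. It is a summand as a bimodule by (b). This proves the first claim.

For $\rE\in\cD_0$, the unit of $\rA$ induces a morphism $\iota_\rE\colon\rE\to\rA\odot\rE$, natural in $\rE$. A left action on $\rE$ factors through a morphism $m\colon\rA\odot\rE\to\rE$ with $m\circ\iota_\rE=\id$. By (C3), the object $\rA\odot\rE$ is isomorphic to a summand of $\rE$. Hence $\iota_\rE$ is invertible and $m=\iota_\rE^{-1}$.

It follows that the action is unique, and that all summands $\rE_x$ of $\rE$ satisfy $x\sim_Rd$. By naturality of $\iota$, every morphism in $\cD_0$ between two modules is a module morphism. The same applies to right actions. So the forgetful functor from bimodules of degree zero to $\cA_\Hc$ is well defined and fully faithful. It is dense because, for $x\in\Hc$, the degree zero summand of the free bimodule $\rA\rE_x\rA$ has underlying object $\rA\odot\rE_x\odot\rA\cong\rE_x$.

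Let $\rE$ and $\rE'$ be bimodules of degree zero. By Theorem \ref{thm:duflo} and (b), both $\rA$ and $\rA(2n)$ are bimodule summands of $\rA\rA$. Hence both $\rE\otimes_\rA\rE'$ and its shift by $2n$ are summands of
$$\rE\otimes_\rA(\rA\rA)\otimes_\rA\rE'\cong\rE\rE'\in\cD_{[0,2n]}.$$
This forces $\rE\otimes_\rA\rE'$ to have degree zero.

Now apply the functor $(-)_{\leq0}$ to the coequaliser $\rE\rA\rE'\rightrightarrows\rE\rE'\to\rE\otimes_\rA\rE'$, using (c). The two parallel morphisms become isomorphisms with a common section, induced by the unit of $\rA$. So they become equal, and the projection induces an isomorphism $\rE\odot\rE'\cong\rE\otimes_\rA\rE'$. These isomorphisms respect the associators, since both associators are induced from that of $\cC$ through the projections.
\end{proof}

We identify $\cA_\Hc$ with the degree zero part of $\cT_\Hc$. Morphisms in $\cT_\Hc$ cannot lower the degree. Those which raise it span the radical $\cT_+$ of $\cT_\Hc$. By Proposition \ref{prop:bimod}, this is a monoidal ideal and
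$$\cT_\Hc/\cT_+\simeq\cA_\Hc^\bbZ.$$

Since $\End(\rA)=\bbC$, there is a largest monoidal ideal $\K$ of $\cC$ not containing $\id_\rA$. The quotient $\ocC=\cC/\K$ is the {\bf $\J$-simple quotient} of $\cS$. Let $\cS_\Hc$ be the additive closure in $\ocC$ of the shifts of $\one$ and of the $\rB_x$ with $x\in\Hc$, as in \cite{MMV}. By (C1), it is closed under products, and it is closed under duals.

\begin{lemma}\label{lem:Jsimple}
The category of $\rA$-bimodules in $\ocC$, and likewise in $\cS_\Hc$, is monoidally equivalent to $\cA_\Hc^\bbZ$.
\end{lemma}

\begin{proof}
As in the proof of Proposition \ref{prop:ideals}, the functor from $\cT_\Hc$ to bimodules in $\ocC$ is full and dense. Its kernel consists of the bimodule morphisms lying in $\K$. All $\rE_x$ belong to one two-sided cell, so $\K$ contains no $\id_{\rE_x(i)}$. Hence the kernel is contained in $\cT_+$.

Conversely, let $f\in\cT_+$. For $\rF,\rG\in\cC$, the morphism
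$$\rA\rF f\rG\rA=(\rA\rF\rA)\otimes_\rA f\otimes_\rA(\rA\rG\rA)$$
lies in $\cT_+$. So the free bimodule functor maps the monoidal ideal of $\cC$ generated by $f$ into $\cT_+$. That ideal therefore does not contain $\id_\rA$, and $f\in\K$.

Finally, the underlying objects of all bimodules lie in $\cS_\Hc$.
\end{proof}

\subsection{The main result}

\begin{definition}
A $2$-representation of $\cS$ is {\bf tempered} if, for all indecomposable objects $X$ and $X'$, there are only finitely many $i\in\bbZ$ such that $X'(i)$ is a summand of $\rB_xX$ for some $x\in W$.
\end{definition}

Cell $2$-representations are tempered, since $\ba$ is bounded. For finite $W$, the condition only says that no indecomposable object is isomorphic to a non-trivial shift of itself.

\begin{theorem}\label{thm-main}
Let $W$ be a Coxeter group of finite rank.
\begin{enumerate}[$($i$)$]
\item\label{m1} Every $2$-representation of $\cS$ has a canonical finite filtration whose layers are direct sums of pure $2$-representations. Every transitive $2$-representation is pure.
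\end{enumerate}
Let $\J$ be any two-sided cell and $\Hc\subset\J$ any diagonal $H$-cell.
\begin{enumerate}[$($i$)$]\setcounter{enumi}{1}
\item\label{m2} The assignment $\Res$ is a biequivalence from $\J$-pure $2$-representations of $\cS$ to $2$-representations of $\cT_\Hc$. It preserves and reflects simplicity and short exact sequences.
\item\label{m3} It restricts to a biequivalence from $\J$-pure $2$-representations of $\ocC$ to $2$-representations of $\cA_\Hc^\bbZ$. The simple $2$-representations of $\ocC$ with apex $\J$, those of $\cS_\Hc$ with apex $\Hc$, and those of $\cA_\Hc^\bbZ$ form biequivalent $2$-categories.
\item\label{m4} The rule $\Res\bfM\simeq\bfN_0^\bbZ$ defines a bijection between equivalence classes of tempered simple $2$-representations $\bfM$ of $\cS$ with apex $\J$ and equivalence classes of simple $2$-representations $\bfN_0$ of $\cA_\Hc$.
\end{enumerate}
\end{theorem}

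\begin{proof}
\eqref{m1} The first claim is Lemma \ref{lem:filt}(i). A transitive $2$-representation has only one non-zero layer, and this layer has only one non-zero summand.

\eqref{m2} We have $\cD=\add\{\rF\rA\rG\mid\rF,\rG\in\cC\}$. So the $\J$-pure $2$-representations of $\cS$ are exactly the $\rA$-generated $2$-representations of $\cC$. By Theorem \ref{thm:duflo}, Propositions \ref{prop:morita} and \ref{prop:ideals} apply.

\eqref{m3} Apply the same two propositions to $\rA$ in $\ocC$ and in $\cS_\Hc$, and use Lemma \ref{lem:Jsimple}. A simple $2$-representation of either category has the stated apex if and only if it is not annihilated by $\rA$. By transitivity, this holds if and only if it is $\rA$-generated.

\eqref{m4} Let $\bfM$ be tempered and simple with apex $\J$. Then $\bfN=\Res\bfM$ is simple. Fix an indecomposable $Y\in\bfN$ and put
$$\bfN_0=\add\{\rE_x\otimes_\rA Y\mid x\in\Hc\},\qquad\Sigma=\{j\in\bbZ\mid Y(j)\in\bfN_0\}.$$
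By Proposition \ref{prop:bimod}, the category $\bfN_0$ is stable under $\cA_\Hc$. So $\Sigma$ contains $0$ and is closed under addition. If $j\in\Sigma$, then by (c) the object $Y(j)$ of $\bfM$ is a summand of $\rB_xY(n)$ for some $x$. As $\bfM$ is tempered, $\Sigma$ is finite. Hence $\Sigma=\{0\}$.

By transitivity, every indecomposable object of $\bfN$ lies in some $\bfN_0(i)$. Suppose that an indecomposable $Y'$ and its shift $Y'(i)$ both lie in $\bfN_0$. By transitivity again, some $Y(j)$ is a summand of some $\rE_x\otimes_\rA Y'$. Then $j$ and $j+i$ both lie in $\Sigma$, so $i=0$. Thus different $\bfN_0(i)$ have no indecomposable object in common.

The ideal generated by all morphisms between different $\bfN_0(i)$ is therefore contained in the radical of $\bfN$. It is also $\cT_\Hc$-stable, because $\rE_x(k)$ maps $\bfN_0(i)$ to $\bfN_0(i+k)$. By simplicity, it is zero. Hence $\cT_+$ acts by zero and $\bfN\simeq\bfN_0^\bbZ$.

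Stable ideals of $\bfN_0^\bbZ$ correspond to those of $\bfN_0$, so $\bfN_0$ is simple. It is determined up to equivalence, being equivalent to the $\cA_\Hc$-sub-$2$-representation generated by any indecomposable object of $\bfN$.

Conversely, let $\bfN_0$ be simple. By \eqref{m2}, there is a simple $\J$-pure $\bfM$, unique up to equivalence, with $\Res\bfM\simeq\bfN_0^\bbZ$. We show that it is tempered. Let $X,X'\in\bfM$ be indecomposable. Choose $\rF\in\cC$ and $Y\in\Res\bfM$ such that $X$ is a summand of $\rF Y$. By Lemma \ref{lem:unit}, there is $\rG\in\cC$ with $\rA\rG X'\neq0$. If $X'(i)$ is a summand of $\rB_xX$, then the module $(\rA\rG X')(i)$ is a summand of
$$(\rA\rG\rB_x\rF\rA)\otimes_\rA Y.$$
Since $\ba$ is bounded, the degrees occurring in the bimodule $\rA\rG\rB_x\rF\rA$ lie in a finite interval independent of $x$. The displayed objects thus involve only finitely many of the $\bfN_0(k)$, which leaves finitely many possibilities for $i$.
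\end{proof}

\section{Examples}\label{sec:eg}

\subsection{Finite and affine groups}

For finite $W$, Theorem \ref{thm-main}\eqref{m4} recovers the reduction to asymptotic categories in \cite{MMMTZ2}, and part \eqref{m2} adds all extensions within a cell.

For example, let $\J=\{w_0\}$. The space $\Hom(\rA\rA,\rA)$ is one-dimensional, so the algebra structure on $\rA$ is unique up to isomorphism, and $\rA\cong\End_{R^W}(R)$. Its centre is $R^W$. Hence $\cT_\Hc$ is the category of finitely generated graded free $R^W$-modules, while $\cA_\Hc$ is that of finite dimensional vector spaces.

Now let $G$ be a simple complex algebraic group of adjoint type, and let $W$ be the semidirect product of its Weyl group and its root lattice. The two-sided cells of $W$ are in bijection with the unipotent classes of $G$, by \cite{Lu2}. Let $F_u$ be a maximal reductive subgroup of the centraliser of a unipotent element $u$. By \cite{Be,BO}, the cell of $u$ contains a diagonal $H$-cell with $\cA_\Hc\simeq\operatorname{Rep}(F_u)$; see also \cite{MMV}. Theorem \ref{thm-main} therefore gives the following.

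\begin{corollary}\label{cor:affine}
For the affine Weyl group $W$, the equivalence classes of tempered simple $2$-representations of $\cS$ are in bijection with the pairs consisting of a unipotent class $(u)$ of $G$ and an equivalence class of simple $2$-representations of $\operatorname{Rep}(F_u)$.
\end{corollary}

\subsection{Beyond the asymptotic category}

\begin{proposition}\label{prop:nontempered}
If $W$ is infinite, then $\cS$ has a simple $2$-representation $\bfM$ which does not factor through the $\J$-simple quotient for its apex $\J$. Equivalently, $\cT_+$ acts non-trivially on $\Res\bfM$. One can choose $\bfM$ positively graded, with one indecomposable object up to shift.
\end{proposition}

\begin{proof}
Let $\cS$ act by tensor products on finitely generated graded free $R$-modules. The sum of all proper stable ideals is proper, so the quotient $\bfM$ by it is simple. The graded endomorphism ring of the object $R$ in $\bfM$ is $R/\mathfrak m$ for a proper homogeneous ideal $\mathfrak m$.

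Let $\partial_s$ be the Demazure operator of $s\in S$, and $\alpha_s$ the simple root. In the left basis $1\otimes1$, $1\otimes\alpha_s/2$ of $\rB_s$, the matrix of right multiplication by $f$ has $\partial_sf$ as an entry. So $\mathfrak m$ is stable under all $\partial_s$. By Chevalley's formula, $\partial_w(\rho^{\ell(w)})$ is a positive number for each $w\in W$. As $W$ is infinite, no power of $\rho$ lies in $\mathfrak m$.

By Lemma \ref{lem:unit}, there is $\rG\in\cD$ such that $\rG\rho^k\colon\rG\to\rG(2k)$ acts non-trivially on $R\in\bfM$ for all $k$. On the other hand, $\rG$ is a summand of some $\rF\rA\rF'$. By adjunction, there is $\rG'\in\cD$ such that $\Hom_{\ocC}(\rG,\rF\rA\rF'(2k))$ is the space of bimodule morphisms $\rA\rG'\rA\to\rA(2k)$ in $\ocC$. This vanishes for large $k$ by Lemma \ref{lem:Jsimple}. Hence $\bfM$ does not factor through $\ocC$.
\end{proof}

\subsection{A Duflo involution which is not a Frobenius algebra}

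Let $W$ be of type $D_m$ with $m\geq4$, acting by signed permutations on an orthonormal basis $e_1,\dots,e_m$. Let $s$ be the simple reflection exchanging $e_1$ and $e_2$. The stabiliser of $e_1$ is the parabolic subgroup $W_K$ with $K=S\setminus\{s\}$. Put $d=w_0s=sw_0$.

\begin{lemma}\label{lem:D}
The element $d$ is a Duflo involution, and $P_{y,d}(1)=1+\langle ye_1,e_1\rangle$ for all $y\in W$.
\end{lemma}

\begin{proof}
Multiplication by $w_0$ permutes the left cells, and right descent sets are constant on left cells \cite{KL1}. The left cell of $s$ consists of elements with a unique reduced expression, which ends in $s$ \cite{Lu1}. So the Duflo involution in the left cell of $d$ is $w_0u$ for such an element $u$. Being an involution, $w_0u$ has left descent set $K$, so $u$ also begins with $s$. The Coxeter graph is a simply laced tree, which forces $u=s$.

The flag variety of $\mathrm{SO}_{2m}$ maps smoothly onto the quadric of dimension $2m-2$, whose torus fixed points are indexed by the vectors $\pm e_i$. The Schubert variety of $d$ is the preimage of the tangent hyperplane section at $e_1$. This section misses $-e_1$, contains the other fixed points, and is a cone with vertex $e_1$ over a smooth quadric of dimension $2m-4$. The primitive cohomology of that quadric has Poincar\'e polynomial $1+q^{m-2}$. By \cite{KL2}, the polynomial $P_{y,d}$ is therefore $1+q^{m-2}$ if $ye_1=e_1$, is $0$ if $ye_1=-e_1$, and is $1$ otherwise.
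\end{proof}

\begin{theorem}\label{thm:counter}
The bimodule $\rB_d$ has no structure of a graded Frobenius algebra in $\cS$.
\end{theorem}

\begin{proof}
Suppose it has one, and put $n=\ba(d)$. If $\rB_d(i)$ is an algebra, then $i\geq n$ by (S3). Also $i\leq n$, since $\rB_d(i)$ is a summand of $\rB_d\rB_d(2i)$. Dually, the coalgebra must be $\rB_d(-n)$. So the structure maps on $\rA=\rB_d(n)$ have the same degrees as in Theorem \ref{thm:duflo}.

The maps $\mu$ and $\delta$ are split, so they remain non-zero in $\cC$. By Lemma \ref{lem:lefschetz}, the scalar $\mu\circ L^n\circ\delta$ is non-zero. As $L$ and $\delta$ are bimodule morphisms, $\rA$ is separable in $\cS$.

By (S4), $\Lambda=\rA\otimes_RQ$ is a separable ring extension of the field $Q$. Every $\Lambda$-module $Y$ is then a summand of the free module $\Lambda\otimes_QY$, so $\Lambda$ is semisimple. The $Q_y$-isotypic components $\Lambda_y$ define a $W$-grading of $\Lambda$, with $\dim_Q\Lambda_y=P_{y,d}(1)$. By semisimplicity, each $a\in\Lambda_y$ satisfies $aba=a$ for some $b$, which we may take in $\Lambda_{y^{-1}}$.

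The ring $\Lambda_e$ is a two-dimensional $Q$-algebra, hence commutative. By the previous sentence it has no non-zero nilpotent element. It is not a field, since it acts on the one-dimensional space $\Lambda_d$. So $\Lambda_e=Q\epsilon_1\oplus Q\epsilon_2$ for orthogonal idempotents $\epsilon_1,\epsilon_2$.

For $0\neq a\in\epsilon_i\Lambda_y\epsilon_j$, choose $b\in\epsilon_j\Lambda_{y^{-1}}\epsilon_i$ with $aba=a$. Then $ab$ and $ba$ are non-zero idempotents, so $ab=\epsilon_i$ and $ba=\epsilon_j$. It follows that each $\epsilon_i\Lambda_y\epsilon_j$ has dimension at most one, and that the sets $G_{ij}=\{y\mid\epsilon_i\Lambda_y\epsilon_j\neq0\}$ satisfy $G_{ij}G_{jk}\subset G_{ik}$ and $G_{ij}^{-1}=G_{ji}$. In particular, $G_{11}$ and $G_{22}$ are subgroups of $W$. By Lemma \ref{lem:D},
\begin{equation}\label{eq:count}
\#\{(i,j)\mid y\in G_{ij}\}=1+\langle ye_1,e_1\rangle\qquad(y\in W).
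\end{equation}

Suppose $G_{12}$ is empty. By \eqref{eq:count}, both subgroups contain $W_K$, and one of them contains $s$. That one is all of $W$, which contradicts \eqref{eq:count} for $y=w_0$.

So $G_{12}$ is non-empty, and the four sets $G_{ij}$ have the same size. Summing \eqref{eq:count} over $W$ shows that $G=G_{11}$ has index $4$. The orbit $Ge_1$ thus has $k\geq2m/4\geq2$ elements. By \eqref{eq:count}, it does not contain $-e_1$, so it contains no pair of opposite vectors.

Let $N\subset W$ be the group of even sign changes. The group $G\cap N$ preserves the orbit, so it fixes each of its $k$ vectors. Hence
$$4=[W:G]\geq[N:G\cap N]\geq2^{\min(k,m-1)}\geq4.$$
Equality gives $GN=W$, so $G$ permutes the coordinate axes transitively. Then $k=m$ and $4\geq2^{m-1}$, which is false for $m\geq4$.
\end{proof}

For $m=4$, the element $d$ has length $11$ and $\ba$-value $7$.

\begin{remark}
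Theorem \ref{thm:counter} also holds over the coinvariant algebra, that is, after reducing all graded morphism spaces modulo $\mathfrak n=R^W_+$. These spaces are free over $R^W$, and the reduction does not change the degree zero maps between unshifted $\rB_x$. So a graded Frobenius structure on the reduction $\bar\rA$ would be separable, by the argument above.

The Hochschild cohomology of a separable algebra vanishes in positive degrees. We can therefore lift $\mu$ to an associative product modulo successive powers of $\mathfrak n$, the obstructions being Hochschild $3$-cocycles. In the same way, we can lift the central element $\one\to\bar\rA\bar\rA$ which defines the section of $\mu$, the obstructions being $1$-cocycles. Both processes terminate for degree reasons. The unit and section identities lift automatically, since $\End(\rA)$ and $\Hom(\one,\rA)$ are one-dimensional and unchanged by the reduction. So $\rA$ would be separable in $\cS$, which the proof above excludes.
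\end{remark}

\end{document}
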